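\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Prop}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Conj}[The]{Conjecture}
\newtheorem{Ex}[The]{Example}
\newtheorem{Lem-Def}[The]{Lemma and Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\lla}{\langle\langle}
\newcommand{\rra}{\rangle\rangle}

\begin{document}

\begin{center}
{\Large\bf Rational Curves on Compact K\"ahler Surfaces with Infinite Fundamental Group}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{1ex}

\noindent{\small{\bf Abstract.} We prove that a non-ruled compact K\"ahler surface $X$ with infinite fundamental group contains at most $c_2(X)$ rational curves. The bound is sharp. This settles Lang's conjecture on rational curves for all surfaces of general type with infinite fundamental group. We also obtain the finiteness of the set of elliptic curves on surfaces of general type with non-elementary hyperbolic fundamental group. Both results follow from a bound, valid in every dimension, on the compact divisors of an infinite Galois cover in terms of its $L^2$ harmonic $(1,\,1)$-forms.}

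\vspace{2ex}

\section{Introduction}

This paper applies the $L^2$ Hodge theory of covering spaces to the problem of counting the curves of low genus on a surface. An irreducible compact curve, with arbitrary singularities, is called {\bf rational}, resp. {\bf elliptic}, if its normalisation has genus $0$, resp. $1$. A surface is called {\bf ruled} if it is bimeromorphic to the product of a compact curve with $\Proj^1$.

\begin{Conj}[{[Lan86]}]\label{Conj:Lang} A smooth complex projective surface of general type contains only finitely many rational curves and only finitely many elliptic curves.
\end{Conj}

This is known when $c_1^2>c_2$ ([Bog77]), and on every surface of general type if only smooth curves are counted ([LM95]). It is open even for rational curves.

An infinite fundamental group is expected to help, since the rational curves of $X$ lift to compact curves in the universal cover. Their finiteness is known under either of the following additional hypotheses:

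\vspace{1ex}

(i)\, $\pi_1(X)$ has a {\bf linear} representation with infinite image. Non-abelian Hodge theory then provides a non-constant map that contracts the rational curves (see [LR96], [Yam10], [EKPR12], and [Hao21], where the hyperbolicity of surfaces with infinite fundamental group is studied);

\vspace{1ex}

(ii)\, $X$ is {\bf K\"ahler hyperbolic} ([Gro91]) or weakly K\"ahler hyperbolic ([BDET22]).

\vspace{1ex}

\noindent For an arbitrary infinite group, finiteness would follow from the holomorphic convexity of the universal cover predicted by the Shafarevich conjecture. However, a counterexample to that conjecture has recently been announced in dimension $2$ ([OAI26]).

Related results appear in the work [MP21] of Marouani and Popovici. They prove that the universal cover of a balanced hyperbolic manifold carries no non-zero closed positive $L^1$ current of bidegree $(1,\,1)$, hence no compact divisor. They also rule out non-zero semi-positive harmonic $L^2$-forms of that bidegree, by showing that the trace of a harmonic form is constant ([MP21, Proposition 1.4, Theorem 1.6 and \S3.3]). Without hyperbolicity, compact divisors can exist. We will see that the classical K\"ahler case of the trace argument, applied to their harmonic projections, limits their number.

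\vspace{2ex}

Throughout, $(X,\,\omega)$ is a connected compact K\"ahler manifold with $\dim_\C X=n\geq 2$, and $\pi:\tX\to X$ is a connected Galois cover whose group $\Gamma$ is {\bf infinite}. For an irreducible subvariety $V\subset X$, let $\Gamma_V\subset\Gamma$ be the image of the fundamental group of the normalisation of $V$, defined up to conjugacy. We call $V$ {\bf small} if $\Gamma_V$ is finite. Rational curves are small, with $\Gamma_V=\{1\}$.

The {\bf $\Gamma$-dimension} $\gamma d(X,\,\Gamma)\in\{1,\dots,n\}$ is the codimension of the largest small subvariety through a very general point (see \S\ref{subsection:background}). One says that $\pi_1(X)$ is {\bf generically large} if $\gamma d(X,\,\pi_1(X))=n$.

\vspace{2ex}

{\bf (I) Case of surfaces}

\vspace{1ex}

{\bf (a)}\, The main result concerns {\bf rational curves}. We write $q(X)=h^{1,\,0}(X)$.

\begin{The}\label{The:rational} Let $X$ be a non-ruled compact K\"ahler surface with {\bf infinite} fundamental group.

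\vspace{1ex}

(i)\, $X$ contains at most $c_2(X)$ rational curves.

\vspace{1ex}

(ii)\, If $\pi_1(X)$ is {\bf generically large}, the number of rational curves is at most
$$h^{1,\,1}(X)-2q(X)=c_2(X)-2\chi(\Oc_X).$$
\end{The}

Both bounds are attained (Example \ref{Ex:sharp}). The group need not be linear, residually finite or torsion-free. Passing to a finite cover, one sees that the rational part of Conjecture \ref{Conj:Lang} is now reduced to simply connected surfaces.

Theorem \ref{The:rational} is also a finiteness criterion: {\it a non-ruled K\"ahler surface with more than $c_2$ rational curves has finite fundamental group}. Nori asked in [Nor83] whether one rational curve of positive self-intersection suffices. We neither use nor obtain an answer to his question.

\vspace{1ex}

{\bf (b)}\, For {\bf elliptic curves}, we need a hypothesis on the group.

\begin{The}\label{The:elliptic} Let $X$ be a smooth projective surface of general type. Suppose that a subgroup of finite index in $\pi_1(X)$ has an infinite quotient of finite exponent. Then Conjecture \ref{Conj:Lang} holds for $X$.

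In particular, it holds whenever $\pi_1(X)$ is, or surjects onto, a non-elementary {\bf Gromov hyperbolic} group.
\end{The}

The case of elliptic curves for an arbitrary infinite group is not settled here, and we prove nothing about transcendental entire curves.

\vspace{2ex}

{\bf (II) Case of arbitrary dimension}

\vspace{1ex}

Both theorems rest on a count of the small divisors. Let $h^{1,\,1}_{(2)}(X,\,\Gamma)<+\infty$ be the von Neumann dimension of the space of harmonic $L^2$-forms of type $(1,\,1)$ on $\tX$.

\begin{The}\label{The:divisors} If $\gamma d(X,\,\Gamma)\geq 2$, then
\begin{equation}\label{eqn:main}\sum_{D}\frac{1}{|\Gamma_D|}\leq h^{1,\,1}_{(2)}(X,\,\Gamma),\end{equation}
where $D$ ranges over all the {\bf small prime divisors} of $X$.
\end{The}

\begin{Cor}\label{Cor:divisors} (i)\, If $X$ contains infinitely many prime divisors with simply connected normalisation, then $X$ has a holomorphic fibration onto a curve whose general fibre is small.

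\vspace{1ex}

(ii)\, If $\gamma d(X,\,\Gamma)\geq 2$ and the finite subgroups of $\Gamma$ have bounded order, the compact prime divisors of $\tX$ form finitely many $\Gamma$-orbits. In particular, their union is a closed analytic subset.
\end{Cor}

Let us indicate which steps of the proof have precedents. The negativity of compact curves in infinite covers is due to Campana ([Cam98]), following Nori ([Nor83]). It does not descend directly to $X$, because the pullback of a divisor of $X$ has infinitely many compact components with periodic coefficients. Gysin maps in $\ell^2$-cohomology were studied by Dingoyan ([Din13]). Results close to those of \S\ref{subsection:null}, which turn divisors of square zero into fibrations, appear in [Tot00] and [Din14].

The additional step is Proposition \ref{Prop:injective}. A Perron--Frobenius argument shows that any {\it square-summable} relation among the compact divisors yields a {\it positive} relation, and that such a relation is {\it finite} on each connected configuration. This lets us compare von Neumann dimensions on $\tX$ in place of Picard numbers on $X$.

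\section{Properties of compact divisors in infinite covers}

In this section, we attach a harmonic form to every compact divisor of $\tX$ and study the linear relations among these forms.

\subsection{Background}\label{subsection:background}

The lift of $\omega$ to $\tX$ is again denoted by $\omega$. It is complete and has infinite volume. We put $\omega_p:=\omega^p/p!$ and $d^c:=(\partial-\bar\partial)/(4\pi i)$. We write $\Lambda$ for the adjoint of $\omega\wedge\cdot$, and $\lla\cdot\,,\,\cdot\rra$, $||\cdot||$ for the $L^2$ inner product and norm. If $\alpha$ and $\beta$ are real $(1,\,1)$-forms that are {\it primitive}, i.e. $\Lambda\alpha=\Lambda\beta=0$, then
\begin{equation}\label{eqn:HR}\alpha\wedge\beta\wedge\omega_{n-2}=-\langle\alpha,\,\beta\rangle\,\omega_n.\end{equation}

We need three standard consequences of completeness (see [Dem97, VIII] or [MP21, \S3.1]). Here ${\cal D}_k$ is the space of smooth compactly supported $k$-forms on $\tX$, and $\Hc^k$ is the space of harmonic $L^2$-forms of degree $k$.

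\vspace{1ex}

$\bullet$ There are cut-off functions $\chi_\nu\in{\cal D}_0$ with $0\leq\chi_\nu\leq 1$, equal to $1$ on any given compact set for $\nu$ large, such that $\varepsilon_\nu:=\sup|d\chi_\nu|\to 0$.

$\bullet$ Harmonic $L^2$-forms are closed and co-closed.

$\bullet$ The space of closed $L^2$-forms of degree $k$ is the orthogonal sum $\Hc^k\oplus\overline{d{\cal D}_{k-1}}$.

\vspace{1ex}

\noindent Since $\omega$ is K\"ahler, $\Hc^k=\bigoplus_{p+q=k}\Hc^{p,\,q}$. The orthogonal projection $H$ onto $\Hc^k$ is real, preserves bidegrees and commutes with $\Gamma$.

The von Neumann dimension $\dim_\Gamma$ of Hilbert $\Gamma$-modules has the following properties ([L\"uc02, \S1.1]). If there is a bounded equivariant injection $E\to E'$, then $\dim_\Gamma E\leq\dim_\Gamma E'$. If $S\subset\Gamma$ is a finite subgroup, then $\dim_\Gamma\ell^2(\Gamma/S)=1/|S|$. We will also use three theorems.

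\begin{The}[{[Ati76]}]\label{The:Atiyah} The numbers $h^{p,\,q}_{(2)}(X,\,\Gamma):=\dim_\Gamma\Hc^{p,\,q}$ are finite and, for every $p$,
$$\sum_q(-1)^q\,h^{p,\,q}_{(2)}(X,\,\Gamma)=\sum_q(-1)^q\,h^{p,\,q}(X).$$
\end{The}

\begin{The}[{[Gro89], [ABR92]}]\label{The:Gromov} If $\tX$ is the {\bf universal} cover and $\Hc^1\neq 0$, there is a proper holomorphic map from $\tX$ onto the unit disc.
\end{The}

\begin{The}[{[Cam94], [Kol93]}]\label{The:reduction} There is an almost holomorphic map $f:X\dashrightarrow Y$ onto a normal compact complex space, with connected fibres, such that:

(a)\, the general fibre of $f$ is small;

(b)\, for $x$ outside a countable union of proper analytic subsets of $X$, every small subvariety through $x$ lies in the fibre of $f$ through $x$.
\end{The}

Almost holomorphic means that the indeterminacy locus does not dominate $Y$. By definition, $\gamma d(X,\,\Gamma)=\dim Y$. It is positive because $\Gamma$ is infinite. If it equals $1$, then $f$ is holomorphic, since an indeterminacy point would be mapped onto the whole curve $Y$.

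Finally, let $V^\nu$ be the normalisation of an irreducible subvariety $V\subset X$. Then $V^\nu\times_X\tX$ is the normalisation of $\pi^{-1}(V)$. So the irreducible components of $\pi^{-1}(V)$ form a $\Gamma$-set isomorphic to $\Gamma/\Gamma_V$, and they are compact if and only if $V$ is small. From (b) and Baire's theorem, we get:
\begin{equation}\label{eqn:cover}\mbox{compact divisors cover a non-empty open subset of }\tX\ \implies\ \gamma d(X,\,\Gamma)=1.\end{equation}

\subsection{Harmonic $L^2$-forms of degree $2$ attached to compact divisors}

Part (i) of the next lemma is the K\"ahler case of the trace argument of [MP21, \S3.3]. In that case it is classical (cf. [Gro91]). Infinite volume is all that is needed for the constant trace to vanish.

\begin{Lem}\label{Lem:index} (i)\, Every form in $\Hc^{1,\,1}$ is {\bf primitive}.

\vspace{1ex}

(ii)\, For all closed real $(1,\,1)$-forms $\alpha,\beta\in{\cal D}_2$, we have
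\begin{equation}\label{eqn:index}\int_{\tX}\alpha\wedge\beta\wedge\omega_{n-2}=-\lla H\alpha,\,H\beta\rra.\end{equation}
\end{Lem}

\noindent{\it Proof.} (i)\, The operator $\Lambda$ is bounded and commutes with the Laplacian. So, for $v\in\Hc^{1,\,1}$, the function $\Lambda v$ is harmonic and $L^2$. It is therefore closed, hence constant, hence zero since the volume is infinite.

(ii)\, The left-hand side of (\ref{eqn:index}) defines a continuous symmetric bilinear form on $L^2$-forms of degree $2$. By Stokes's theorem, it vanishes when one argument is closed and the other lies in $\overline{d{\cal D}_1}$. Now $\alpha-H\alpha$ and $\beta-H\beta$ lie in $\overline{d{\cal D}_1}$, so we may replace $\alpha,\beta$ with $H\alpha,H\beta$. The result follows from (i) and (\ref{eqn:HR}). \hfill $\Box$

\vspace{2ex}

Let $Z\subset\tX$ be a compact prime divisor. If $R$ is a divisor on an open neighbourhood $W$ of $Z$, put
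$$Z\cdot R:=\int_Z c_1(\Oc_W(R))\wedge\omega_{n-2}.$$
This number vanishes if $R$ is principal. If $R$ is effective and does not contain $Z$, it is the volume of the $(n-2)$-dimensional intersection cycle of $Z$ and $R$. In that case,
\begin{equation}\label{eqn:positivity}Z\cdot R\geq 0,\quad\mbox{with equality if and only if}\quad Z\cap|R|=\emptyset,\end{equation}
where $|R|$ denotes the support of $R$.

Let $s_Z$ be the canonical section of $\Oc(Z)$. Since $Z$ is compact, we can choose a smooth Hermitian metric on $\Oc(Z)$ such that $|s_Z|=1$ outside a compact set. Its Chern form $\theta_Z$ lies in ${\cal D}_2$ and satisfies the Poincar\'e--Lelong equation
\begin{equation}\label{eqn:PL}dd^c\log|s_Z|^2=[Z]-\theta_Z.\end{equation}

\begin{Lem-Def}\label{Lem-Def:v} The real form $v_Z:=H\theta_Z\in\Hc^{1,\,1}$ depends only on $Z$. We call it the {\bf harmonic form of $Z$}. The map $Z\mapsto v_Z$ is $\Gamma$-equivariant and
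\begin{equation}\label{eqn:Gram}\lla v_Z,\,v_{Z'}\rra=-Z\cdot Z'\end{equation}
for all compact prime divisors $Z,Z'$. In particular, $\lla v_Z,\,v_{Z'}\rra\leq 0$ if $Z\neq Z'$, with equality if and only if $Z\cap Z'=\emptyset$.
\end{Lem-Def}

\noindent{\it Proof.} Two choices of $\theta_Z$ differ by $dd^c$ of a function in ${\cal D}_0$, which is annihilated by $H$. This gives independence of the metric, hence equivariance. Pairing (\ref{eqn:PL}) with the closed compactly supported form $\theta_{Z'}\wedge\omega_{n-2}$ gives $Z\cdot Z'=\int\theta_Z\wedge\theta_{Z'}\wedge\omega_{n-2}$. It remains to apply (\ref{eqn:index}) and (\ref{eqn:positivity}). \hfill $\Box$

\vspace{2ex}

We extend $\theta_F$, $v_F$ and $F\cdot R$ by linearity to finite real combinations $F$ of compact prime divisors.

\subsection{Case of a vanishing harmonic form}\label{subsection:null}

We first prove a $\partial\bar\partial$-lemma by the cut-off technique. It requires no spectral gap, so it applies to amenable groups as well.

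\begin{Lem}\label{Lem:ddbar} Let $\theta\in{\cal D}_2$ be a closed real $(1,\,1)$-form such that $H\theta=0$ and $\int_{\tX}\theta\wedge\omega_{n-1}=0$. Then $\theta=dd^c\varphi$ for a smooth real function $\varphi$ on $\tX$.
\end{Lem}

\noindent{\it Proof.} $\bullet$ {\it Solving for the trace.} The function $\psi:=\Lambda\theta$ has compact support and integral zero. Let $U\Subset\tX$ be a smoothly bounded connected open set containing its support. For a real function $w\in{\cal D}_0$ with mean value $w_U$ on $U$, the Poincar\'e inequality on $U$ gives
$$\bigg|\int_{\tX}\psi\,w\,\omega_n\bigg|=\bigg|\int_U\psi\,(w-w_U)\,\omega_n\bigg|\leq C\,||dw||.$$
By the Riesz representation theorem, there is a real form $\xi\in\overline{d{\cal D}_0}$ with $d^\star\xi=\psi$ in the sense of distributions.

Write $\xi=\lim dw_k$ with $w_k\in{\cal D}_0$. By the Poincar\'e inequality on larger domains, $w_k-(w_k)_U$ converges in $W^{1,\,2}_{loc}$ to a function $\varphi_0$ with $d\varphi_0=\xi$. Then $d^\star d\varphi_0=\psi$, so $\varphi_0$ is smooth. On functions, $\Lambda dd^c$ is a non-zero constant multiple of $d^\star d$. Hence a multiple $\varphi$ of $\varphi_0$ satisfies
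$$\Lambda dd^c\varphi=\Lambda\theta\qquad\mbox{and}\qquad||d\varphi||<+\infty.$$

$\bullet$ {\it Vanishing of the primitive part.} The form $\alpha:=\theta-dd^c\varphi$ is real, closed and primitive. Take $\nu$ so large that $\chi_\nu=1$ on the support of $\theta$. By (\ref{eqn:HR}),
$$||\chi_\nu\alpha||^2=-\int_{\tX}\theta\wedge\alpha\wedge\omega_{n-2}+\int_{\tX}\chi_\nu^2\,dd^c\varphi\wedge\alpha\wedge\omega_{n-2}.$$
By Stokes's theorem and (\ref{eqn:index}), the first term equals $-\int\theta\wedge\theta\wedge\omega_{n-2}=||H\theta||^2=0$. The second term equals
$$-2\int_{\tX}\chi_\nu\,d\chi_\nu\wedge d^c\varphi\wedge\alpha\wedge\omega_{n-2},$$
which is at most $C_n\,\varepsilon_\nu\,||d\varphi||\,||\chi_\nu\alpha||$. Thus $||\chi_\nu\alpha||\leq C_n\,\varepsilon_\nu\,||d\varphi||$. Letting $\nu\to+\infty$, we get $\alpha=0$. \hfill $\Box$

\begin{Prop}\label{Prop:null} Let $F=\sum c_Z\,Z$ be a non-empty finite sum of compact prime divisors of $\tX$, with real coefficients $c_Z>0$ and connected support. If $v_F=0$, then $\gamma d(X,\,\Gamma)=1$.
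\end{Prop}

\noindent{\it Proof.} $\bullet$ {\it A pluriharmonic function.} Since $\Gamma$ is infinite and acts properly, there are $\gamma_1,\gamma_2\in\Gamma$ such that $|F|$, $\gamma_1|F|$ and $\gamma_2|F|$ are pairwise disjoint. The form $\theta:=(\gamma_1)_\star\theta_F-(\gamma_2)_\star\theta_F$ satisfies $H\theta=0$ because $v_F=0$. It satisfies $\int\theta\wedge\omega_{n-1}=0$ because $\omega$ is invariant. So $\theta=dd^c\varphi$ by Lemma \ref{Lem:ddbar}. Put
$$\lambda:=\sum c_Z\log|s_Z|^2,\qquad u:=\varphi+\lambda\circ\gamma_1^{-1}-\lambda\circ\gamma_2^{-1}.$$
By (\ref{eqn:PL}), $dd^cu=[\gamma_1F]-[\gamma_2F]$. Thus $u$ is pluriharmonic on the connected open set $\Omega:=\tX\setminus(\gamma_1|F|\cup\gamma_2|F|)$. It tends to $-\infty$ along $\gamma_1|F|$, so by real analyticity it is not constant on any non-empty open subset of $\Omega$. By the maximum principle, $u$ is constant on the connected compact analytic set $|F|\subset\Omega$. Subtracting a constant, we may assume that $u=0$ on $|F|$.

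\vspace{1ex}

$\bullet$ {\it A holomorphic function near $|F|$.} For $x\in|F|$, let $g_x$ be the unique holomorphic germ at $x$ with $\mbox{Re}\,g_x=u$ and $g_x(x)=0$. It takes imaginary values on every local branch of $|F|$ at $x$, so it vanishes on these branches by the open mapping theorem. Hence, for $y\in|F|$ close to $x$, the germ at $y$ of a representative of $g_x$ is $g_y$.

The germs $g_x$ therefore form a section of the sheaf $\Oc_{\tX}$ over the compact set $|F|$. This section extends to a holomorphic function $g$ on a connected open neighbourhood $W$ of $|F|$. The function $g$ is non-constant and vanishes on $|F|$.

\vspace{1ex}

$\bullet$ {\it Compactness of its level sets.} Write $\mbox{div}(g)=G+R$, where $G$ is supported on $|F|$ and $R$ is an effective divisor on $W$ with no component in $|F|$. By (\ref{eqn:Gram}),
$$0=F\cdot\mbox{div}(g)=-\lla v_F,\,v_G\rra+F\cdot R=F\cdot R.$$
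Since all the $c_Z$ are positive, (\ref{eqn:positivity}) shows that $|R|\cap|F|=\emptyset$.

Choose an open set $W'$ with $|F|\subset W'\Subset W\setminus|R|$, and put $\varepsilon:=\min_{\partial W'}|g|>0$. For $|t|<\varepsilon$, the set $W'\cap\{g=t\}$ is compact and is either empty or a hypersurface. These sets cover the non-empty open set $W'\cap\{|g|<\varepsilon\}$. We conclude by (\ref{eqn:cover}). \hfill $\Box$

\subsection{Square-summable combinations of compact divisors}

Fix distinct small prime divisors $D_1,\dots,D_m$ of $X$. Let $I$ be the set of irreducible components of $\pi^{-1}(D_1\cup\dots\cup D_m)$. As a $\Gamma$-set,
\begin{equation}\label{eqn:I}I\simeq\Gamma/\Gamma_{D_1}\sqcup\dots\sqcup\Gamma/\Gamma_{D_m}.\end{equation}
Make $I$ into a graph by joining two distinct divisors when they meet.

The members of $I$ are compact and form a locally finite family, so each of them meets finitely many others. Since there are only $m$ orbits, the valencies of the graph and the norms $||v_Z||$, $Z\in I$, are bounded. By Lemma and Definition \ref{Lem-Def:v}, Lemma \ref{Lem:PF} of the Appendix applies to the family $(v_Z)_{Z\in I}$, with the same graph. In particular, we get a bounded equivariant operator
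$$\Phi:\ell^2(I,\,\R)\longrightarrow\Hc^{1,\,1},\qquad c\longmapsto\sum_{Z\in I}c_Z\,v_Z,$$
with values in the real forms.

\begin{Prop}\label{Prop:injective} If $\gamma d(X,\,\Gamma)\geq 2$, the operator $\Phi$ is {\bf injective}.
\end{Prop}

\noindent{\it Proof.} Suppose it is not. By Lemma \ref{Lem:PF}, there is a connected component $J$ of the graph such that $\ker\Phi\cap\ell^2(J,\,\R)$ is a line. This line contains a unique unit vector $c$ with $c_Z>0$ for all $Z\in J$.

We claim that $J$ is {\it finite}. Suppose that $Z$ and $\gamma Z$ both lie in $J$. Then $\gamma J=J$, since $\Gamma$ permutes the connected components. By uniqueness, $\gamma$ fixes $c$, so $c_{\gamma Z}=c_Z$. Thus $c$ is a positive constant on the intersection of $J$ with each of the $m$ orbits. As $c$ is square-summable, these intersections are finite, which proves the claim.

The finite sum $F:=\sum_{Z\in J}c_Z\,Z$ has positive coefficients and connected support, and $v_F=\Phi(c)=0$. Proposition \ref{Prop:null} gives $\gamma d(X,\,\Gamma)=1$, a contradiction. \hfill $\Box$

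\vspace{2ex}

\noindent$\bullet$ {\bf Proof of Theorem \ref{The:divisors}.} Since the forms $v_Z$ are real, the complexification $\ell^2(I,\,\C)\to\Hc^{1,\,1}$ of $\Phi$ is also injective. By (\ref{eqn:I}),
$$\sum_{j=1}^m\frac{1}{|\Gamma_{D_j}|}=\dim_\Gamma\ell^2(I,\,\C)\leq\dim_\Gamma\Hc^{1,\,1}.$$
This holds for every finite set of small prime divisors, so (\ref{eqn:main}) follows. \hfill $\Box$

\vspace{2ex}

\noindent$\bullet$ {\bf Proof of Corollary \ref{Cor:divisors}.} (i)\, The sum in (\ref{eqn:main}) is infinite, so $\gamma d(X,\,\Gamma)=1$. The map of Theorem \ref{The:reduction} is the required fibration.

(ii)\, If $M$ bounds the orders of the finite subgroups of $\Gamma$, there are at most $M\,h^{1,\,1}_{(2)}(X,\,\Gamma)$ small prime divisors. The compact prime divisors of $\tX$ are exactly the components of their inverse images. \hfill $\Box$

\section{Properties of surfaces with infinite fundamental group}

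From now on, $n=2$. The topological Euler characteristic is denoted by $e$, so $e(X)=c_2(X)$.

\subsection{Case of rational curves}

\noindent$\bullet$ {\bf Proof of (ii) of Theorem \ref{The:rational}.} Take $\Gamma=\pi_1(X)$, so that $\gamma d(X,\,\Gamma)=2$. Every rational curve contributes $1$ to the sum in (\ref{eqn:main}). Hence there are at most $h^{1,\,1}_{(2)}(X,\,\Gamma)$ of them.

By Theorem \ref{The:Gromov} and (\ref{eqn:cover}), $\Hc^1=0$. The Hodge star operator then gives $\Hc^3=0$, while $\Hc^0=0$ because the volume is infinite. Theorem \ref{The:Atiyah} with $p=1$ and with $p=0$ now reads
\begin{equation}\label{eqn:numbers}h^{1,\,1}_{(2)}(X,\,\Gamma)=h^{1,\,1}(X)-2q(X),\qquad\chi(\Oc_X)=h^{0,\,2}_{(2)}(X,\,\Gamma)\geq 0.\end{equation}
Finally, $c_2=2-4q+2h^{2,\,0}+h^{1,\,1}$ and $\chi(\Oc_X)=1-q+h^{2,\,0}$. So $h^{1,\,1}-2q=c_2-2\chi(\Oc_X)$. \hfill $\Box$

\vspace{2ex}

\noindent$\bullet$ {\bf Proof of (i) of Theorem \ref{The:rational}.} Take again $\Gamma=\pi_1(X)$. If $\gamma d(X,\,\Gamma)=2$, the result follows from (ii) and (\ref{eqn:numbers}). Otherwise, there is a holomorphic map $f:X\to B$ onto a smooth curve, with connected fibres, whose general fibre $F$ is small. The genus of $F$ is positive since $X$ is not ruled.

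We first reduce to a base of positive genus. Give $B$ the orbifold structure defined by the multiple fibres. There is an exact sequence ([CKO03, Lemma 4.2])
$$\pi_1(F)\longrightarrow\pi_1(X)\longrightarrow\pi_1^{orb}(B)\longrightarrow 1.$$
So $\pi_1^{orb}(B)$ is infinite. It therefore has a subgroup of finite index isomorphic to the fundamental group of a compact Riemann surface of positive genus. Let $X'\to X$ be the corresponding \'etale cover, of degree $N$. Then $b_1(X')>0$, so the Albanese map of $X'$ is non-constant.

Let $f':X'\to B'$ be the Stein factorisation of $X'\to B$. Its general fibre $F'$ is an \'etale cover of $F$, and $\pi_1(F')$ has finite image in $\pi_1(X')$. Hence the Albanese map contracts $F'$, and so it factors through $B'$. Thus both $B'$ and $F'$ have positive genus.

Every rational curve of $X'$ is now a component of a singular fibre $F'_b$ of $f'$. Let $r_b$ be the number of rational components of $F'_b$. Since $e(B')\,e(F')\geq 0$, the formula for the Euler characteristic of a fibration ([BHPV04, III.11.4]) and Lemma \ref{Lem:fibre} give
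$$c_2(X')=e(B')\,e(F')+\sum_b\big(e(F'_b)-e(F')\big)\geq\sum_b r_b.$$
So $X'$ contains at most $c_2(X')=N\,c_2(X)$ rational curves. Since $\Proj^1$ is simply connected, the inverse image in $X'$ of a rational curve of $X$ consists of exactly $N$ rational curves. The result follows. \hfill $\Box$

\begin{Ex}\label{Ex:sharp}{\rm (a)\, Let $X$ be the blow-up of a $2$-dimensional complex torus at $k$ distinct points. Its fundamental group is generically large. It has exactly $k$ rational curves, and $k=c_2(X)=h^{1,\,1}(X)-2q(X)$.

(b)\, Let $X$ be a general Weierstrass elliptic surface over an elliptic curve, with $\chi(\Oc_X)=d\geq 1$. Its rational curves are its $12d=c_2(X)$ nodal fibres, while $c_2(X)-2\chi(\Oc_X)=10d$. So the bound in (i) of Theorem \ref{The:rational} is attained by minimal surfaces, and the hypothesis in (ii) cannot be dropped.}
\end{Ex}

\subsection{Case of elliptic curves}

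Here we use the freedom to choose a cover other than the universal one. We need the following standard observation.

\begin{Lem}\label{Lem:horizontal} Let $f:X\to B$ be a holomorphic map onto a smooth curve, with connected fibres, whose general fibre $F$ is small. Then every small curve lies in a fibre of $f$.
\end{Lem}

\noindent{\it Proof.} Let $C$ be an irreducible curve with $f(C)=B$. Remove finitely many points from $B$ to get an open set $B^0$ over which $f$ is a submersion and $C^\nu\to B$ is unramified. Let $X^0\subset X$ and $C^0\subset C^\nu$ be its inverse images.

The kernel of $\pi_1(X^0)\to\pi_1(B^0)$ is the image of $\pi_1(F)$, and the image of $\pi_1(C^0)$ in $\pi_1(B^0)$ has finite index. Since $\pi_1(X^0)\to\Gamma$ is surjective, $\Gamma_F$ is normal and $\Gamma_F\,\Gamma_C$ has finite index in $\Gamma$. As $\Gamma_F$ is finite and $\Gamma$ is infinite, $\Gamma_C$ is infinite. \hfill $\Box$

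\vspace{2ex}

\noindent$\bullet$ {\bf Proof of Theorem \ref{The:elliptic}.} Under a finite \'etale cover, the components of the inverse image of a rational or elliptic curve are rational or elliptic, and the surface remains of general type. So we may assume that $\pi_1(X)$ itself has an infinite quotient $\Gamma$ of finite exponent $N$.

If $C$ is rational or elliptic, $\Gamma_C$ is a quotient of $(\Z/N\Z)^2$. Thus $C$ is small and $|\Gamma_C|\leq N^2$.

If $\gamma d(X,\,\Gamma)=2$, Theorem \ref{The:divisors} shows that there are at most $N^2\,h^{1,\,1}_{(2)}(X,\,\Gamma)$ such curves. If $\gamma d(X,\,\Gamma)=1$, Lemma \ref{Lem:horizontal} shows that they lie in the fibres of the map of Theorem \ref{The:reduction}. The smooth fibres have genus at least $2$ because $X$ is of general type. So the curves in question are among the finitely many components of the singular fibres.

The last assertion follows from the theorem of Ivanov and Ol'shanskii ([IO96]): for every non-elementary hyperbolic group $G$, there is an integer $N\geq 1$ such that the quotient of $G$ by the subgroup generated by all $N$-th powers is infinite. \hfill $\Box$

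\section{Appendix}

We prove the two elementary lemmas used above.

\vspace{2ex}

\noindent{\bf (1)\, Families of pairwise obtuse vectors}

\vspace{1ex}

The first one is the Perron--Frobenius argument familiar from Zariski's lemma, written for square-summable coefficients.

\begin{Lem}\label{Lem:PF} Let $(v_i)_{i\in I}$ be a countable bounded family in a real Hilbert space $E$ such that $a_{ij}:=\langle v_i,\,v_j\rangle\leq 0$ for $i\neq j$. Join $i\neq j$ by an edge when $a_{ij}<0$, and suppose that this graph has bounded valency.

\vspace{1ex}

(i)\, The map $c\mapsto\sum c_iv_i$ extends to a bounded operator $\Phi:\ell^2(I,\,\R)\to E$.

\vspace{1ex}

(ii)\, Its kernel is the orthogonal sum of the spaces $K_J:=\ker\Phi\cap\ell^2(J,\,\R)$, where $J$ ranges over the connected components of the graph.

\vspace{1ex}

(iii)\, Each $K_J$ is either zero or a line spanned by a function that is {\bf positive} everywhere on $J$.
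\end{Lem}

\noindent{\it Proof.} (i)\, Let $k$ bound the valencies and let $A:=\sup||v_i||^2$. Since $2|c_ic_j|\leq c_i^2+c_j^2$,
$$\sum_{i,j}|a_{ij}|\,|c_i|\,|c_j|\leq A\,(k+1)\sum_ic_i^2.$$
So $\Phi$ is bounded, and $||\Phi c||^2=\sum a_{ij}c_ic_j$ with absolute convergence.

(ii)\, The spaces $\Phi(\ell^2(J,\,\R))$ are pairwise orthogonal. Hence $\Phi c=0$ if and only if $\Phi$ annihilates the restriction of $c$ to every $J$.

(iii)\, Let $c\in K_J$ and put $|c|:=(|c_i|)_i$. For $i\neq j$, we have $a_{ij}|c_i|\,|c_j|\leq a_{ij}c_ic_j$. Thus $||\Phi|c|\,||^2\leq||\Phi c||^2=0$, so $|c|\in K_J$. If $c_i=0$ for some $i\in J$, then
$$0=\langle\Phi|c|,\,v_i\rangle=\sum_{j\neq i}a_{ij}\,|c_j|.$$
All the terms are non-positive, so $c$ vanishes at every neighbour of $i$. By connectedness, $c=0$. Evaluation at any vertex is therefore injective on $K_J$, so $\dim K_J\leq 1$. If $c\neq 0$, the function $|c|$ is a positive generator. \hfill $\Box$

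\vspace{2ex}

\noindent{\bf (2)\, Rational components of a fibre}

\begin{Lem}\label{Lem:fibre} Let $f:X\to B$ be a holomorphic map from a compact K\"ahler surface onto a smooth curve, with connected fibres and general fibre $F$ of genus $g\geq 1$. Then every fibre $F_b$ has at most $e(F_b)-e(F)$ rational components.
\end{Lem}

\noindent{\it Proof.} Let $C$ be the reduced curve underlying $F_b$. Let $k$ be the number of its components and $G$ the sum of their geometric genera. For $x\in C$, let $\mu_x$ be the number of local branches and $\delta_x\geq\mu_x-1$ the $\delta$-invariant. The normalisation of $C$ gives
$$e(C)=2k-2G-\sum_x(\mu_x-1),\qquad h^1(\Oc_C)=G+\sum_x\delta_x-k+1,\qquad G\leq h^1(\Oc_C).$$
Moreover, $h^1(\Oc_C)\leq h^1(\Oc_{F_b})=g$, the equality being [BHPV04, III.11.2]. Hence $G\leq g$ and $\sum(\mu_x-1)\leq g-G+k-1$. It follows that
$$e(F_b)-e(F)=e(C)-(2-2g)\geq(k-1)+(g-G).$$
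If some component is not rational, there are at most $k-1$ rational ones, and the right-hand side is at least $k-1$. If all $k$ components are rational, then $G=0$ and the right-hand side is at least $k$. \hfill $\Box$

\vspace{3ex}

\noindent{\bf References.}

\begingroup
\setlength{\parindent}{0pt}
\setlength{\parskip}{1ex}

[ABR92]\, D. Arapura, P. Bressler, M. Ramachandran --- {\it On the Fundamental Group of a Compact K\"ahler Manifold} --- Duke Math. J. {\bf 68} (1992), 477-488.

[Ati76]\, M. F. Atiyah --- {\it Elliptic Operators, Discrete Groups and von Neumann Algebras} --- Ast\'erisque {\bf 32-33} (1976), 43-72.

[BDET22]\, F. Bei, S. Diverio, P. Eyssidieux, S. Trapani --- {\it Weakly K\"ahler Hyperbolic Manifolds and the Green--Griffiths--Lang Conjecture} --- arXiv:2204.04096.

[BHPV04]\, W. Barth, K. Hulek, C. Peters, A. Van de Ven --- {\it Compact Complex Surfaces} --- 2nd edition, Springer, 2004.

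[Bog77]\, F. Bogomolov --- {\it Families of Curves on a Surface of General Type} --- Dokl. Akad. Nauk SSSR {\bf 236} (1977), 1041-1044.

[Cam94]\, F. Campana --- {\it Remarques sur le rev\^etement universel des vari\'et\'es k\"ahl\'eriennes compactes} --- Bull. Soc. Math. France {\bf 122} (1994), 255-284.

[Cam98]\, F. Campana --- {\it Negativity of Compact Curves in Infinite Covers of Projective Surfaces} --- J. Algebraic Geom. {\bf 7} (1998), 673-693.

[CKO03]\, F. Catanese, J. Keum, K. Oguiso --- {\it Some Remarks on the Universal Cover of an Open K3 Surface} --- Math. Ann. {\bf 325} (2003), 279-286.

[Dem97]\, J.-P. Demailly --- {\it Complex Analytic and Differential Geometry} --- online book, Institut Fourier.

[Din13]\, P. Dingoyan --- {\it Some Mixed Hodge Structures on $l^2$-Cohomology Groups of Coverings of K\"ahler Manifolds} --- Math. Ann. {\bf 357} (2013), 1119-1174.

[Din14]\, P. Dingoyan --- {\it A Factorisation Theorem for Curve with Vanishing Self-Intersection} --- arXiv:1405.3593.

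[EKPR12]\, P. Eyssidieux, L. Katzarkov, T. Pantev, M. Ramachandran --- {\it Linear Shafarevich Conjecture} --- Ann. of Math. {\bf 176} (2012), 1545-1581.

[Gro89]\, M. Gromov --- {\it Sur le groupe fondamental d'une vari\'et\'e k\"ahl\'erienne} --- C. R. Acad. Sci. Paris, S\'er. I, {\bf 308} (1989), 67-70.

[Gro91]\, M. Gromov --- {\it K\"ahler Hyperbolicity and $L^2$ Hodge Theory} --- J. Diff. Geom. {\bf 33} (1991), 263-292.

[Hao21]\, F. Hao --- {\it $\pi_1$-Small Divisors and Fundamental Groups of Varieties} --- arXiv:2104.01608.

[IO96]\, S. V. Ivanov, A. Yu. Ol'shanskii --- {\it Hyperbolic Groups and Their Quotients of Bounded Exponents} --- Trans. Amer. Math. Soc. {\bf 348} (1996), 2091-2138.

[Kol93]\, J. Koll\'ar --- {\it Shafarevich Maps and Plurigenera of Algebraic Varieties} --- Invent. Math. {\bf 113} (1993), 177-215.

[Lan86]\, S. Lang --- {\it Hyperbolic and Diophantine Analysis} --- Bull. Amer. Math. Soc. {\bf 14} (1986), 159-205.

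[LM95]\, S. Lu, Y. Miyaoka --- {\it Bounding Curves in Algebraic Surfaces by Genus and Chern Numbers} --- Math. Res. Lett. {\bf 2} (1995), 663-676.

[LR96]\, B. Lasell, M. Ramachandran --- {\it Observations on Harmonic Maps and Singular Varieties} --- Ann. Sci. \'Ec. Norm. Sup. {\bf 29} (1996), 135-148.

[L\"uc02]\, W. L\"uck --- {\it $L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory} --- Springer, 2002.

[MP21]\, S. Marouani, D. Popovici --- {\it Some Properties of Balanced Hyperbolic Compact Complex Manifolds} --- arXiv e-print, July 2021.

[Nor83]\, M. V. Nori --- {\it Zariski's Conjecture and Related Problems} --- Ann. Sci. \'Ec. Norm. Sup. {\bf 16} (1983), 305-344.

[OAI26]\, OpenAI --- {\it A Surface Counterexample to Shafarevich Holomorphic Convexity} --- preprint, September 2026, github.com/openai/math.

[Tot00]\, B. Totaro --- {\it The Topology of Smooth Divisors and the Arithmetic of Abelian Varieties} --- Michigan Math. J. {\bf 48} (2000), 611-624.

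[Yam10]\, K. Yamanoi --- {\it On Fundamental Groups of Algebraic Varieties and Value Distribution Theory} --- Ann. Inst. Fourier {\bf 60} (2010), 551-563.

\endgroup

\end{document}
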